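\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\allowdisplaybreaks

\title{On the size of chaos for diffusions with logarithmic interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ Brownian particles on a torus, coupled by a mean-field force with a singularity of order $1/|x|$. Examples are the viscous vortex model, the planar Coulomb gas and the Keller--Segel system. We prove that, for every $m$, the $m$-particle correlation function has size $O(N^{1-m})$ in total variation and admits a complete expansion in powers of $1/N$. The force may have \emph{any strength and any sign}, and the result holds as long as the mean-field solution stays smooth. For the vortex model the bound is uniform in time at every viscosity. The main tool is an energy estimate in the Wiener algebra.
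\end{abstract}

\maketitle

\section{Introduction}

\emph{Propagation of chaos} means that any fixed number of particles in a large, weakly coupled system remain almost independent. The \emph{size of chaos} measures what is left of their dependence. It is described by correlation functions, which encode the corrections to the mean-field equation and the deviations of the empirical measure from Gaussian behavior. Since Bogolyubov, such corrections have been computed by postulating that the correlation of $m$ particles is of order $N^{1-m}$ and truncating the BBGKY hierarchy accordingly.

\medskip

We study this postulate for the system
\begin{equation}\label{eq:sde}
dX_i=\frac1N\sum_{j\neq i}K(X_i-X_j)\,dt+\sqrt2\,dB_i,\qquad i=1,\dots,N,
\end{equation}
on the torus $\TT^d$, $d\ge2$, with independent initial positions of density $\rho_0$. Its mean-field equation is
\begin{equation}\label{eq:pde}
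\partial_t\rho=\Delta\rho-\nabla\cdot(\rho\,K*\rho),\qquad \rho(0)=\rho_0.
\end{equation}
Let $F_m(t)$ be the joint law of $m$ distinct particles chosen uniformly at random. The correlation functions $G_m$ are defined by
\begin{equation}\label{eq:G}
F_S=\sum_{\pi\vdash S}\prod_{B\in\pi}G_B .
\end{equation}
Here $F_S$ denotes $F_{|S|}$ in the variables $(x_i)_{i\in S}$, the sum runs over the partitions of $S$, and products are tensor products. Thus $G_1=F_1$ and $G_2=F_2-F_1\otimes F_1$. The postulate reads
\begin{equation}\label{eq:size}
G_m=O(N^{1-m})\qquad\text{for every } m\geq1.
\end{equation}
Our force $K$ is odd and behaves like $1/|x|$. The main examples are built from the Green function $V$ of $\TT^2$, normalized so that $V(x)+\log|x|$ is smooth near the origin:
\[
K=\beta\nabla^\perp V\ \ \text{(vortices)},\qquad K=-\beta\nabla V\ \ \text{(Coulomb gas)},\qquad K=\beta\nabla V\ \ \text{(Keller--Segel)}.
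\]
The constant $\beta>0$ is an inverse viscosity or an inverse temperature.

\medskip

Three difficulties stand in the way of \eqref{eq:size}. First, the hierarchy is not closed, because $G_m$ is driven by $G_{m+1}$. Second, the force scales like the diffusion, and in the plane it is not square integrable. Third, for strong attraction the particles collapse in finite time \cite{FT}, so the marginals need not be regular. The required precision is also high: the central limit theorem only suggests $G_m=O(N^{-m/2})$.

\medskip

For regular interactions the question is well understood. Hierarchies for correlations and their expansions were studied by Paul, Pulvirenti \& Simonella \cite{PPS} and Paul \& Pulvirenti \cite{PP}. The bound \eqref{eq:size} was proved by Duerinckx \cite{Du} for smooth Newtonian dynamics, and by Hess-Childs \& Rowan \cite{HR} for diffusions with a \emph{bounded} force. Versions that are uniform in time are due to Bernou \& Duerinckx \cite{BD} and to Xie \cite{Xi}, who works with Fourier coefficients. The work closest to ours is that of Duerinckx \& Jabin \cite{DJ}. They obtain non-optimal correlation estimates for square integrable forces, improve them in part through the hierarchy, and point out that \eqref{eq:size} has remained out of reach beyond bounded forces. See also Khoury \& Jabin \cite{KJ} for an approach by duality.

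For the three examples above, the literature concerns the lowest orders. Propagation of chaos for vortices goes back to Osada \cite{Os} and Fournier, Hauray \& Mischler \cite{FHM}. Rates were obtained by Jabin \& Wang \cite{JW} and, uniformly in time, by Guillin, Le Bris \& Monmarch\'e \cite{GLM}. The sharp rate for marginals at high viscosity is due to S.~Wang \cite{Wa}. For logarithmic gases we refer to Bresch, Jabin \& Wang \cite{BJW}, to Chodron de Courcel, Rosenzweig \& Serfaty \cite{CRS1,CRS2}, and to the recent sharp estimates in \cite{DGR,WZ}. Gaussian fluctuations are treated in \cite{WZZ,WZ}. We know of no proof of \eqref{eq:size} to all orders for any of these models, even for small $\beta$.

\subsection{Aim and outline of the present paper}
We prove \eqref{eq:size} in total variation for all $m$ and all $\beta$, together with an expansion of $G_m$ to any order.

The main idea comes from the work of Bruell \& Granero-Belinch\'on \cite{BG} on thin films with surfactant. In the Wiener algebra, the dissipation of a parabolic equation controls two full derivatives in $L^1$ in time. A coupling of the same order as the diffusion can therefore be absorbed if its algebra norm is small. We apply this estimate to \emph{test functions}. After symmetrization, the singular force costs exactly two derivatives. The small quantity is the distance of the empirical measure from $\rho$, so that $\beta$ need not be small.

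Several other ingredients are borrowed. The symmetrization is that of Delort and Schochet \cite{De,Sc}. Norms dual to the Wiener algebra were used for nonlinear parabolic equations in \cite{LS,BCGK}. Estimating an empirical measure through its mild formulation is the strategy of \cite{ORT}. Improving a rough bound through the hierarchy appears in \cite{DJ}. Lemma \ref{lem:pairs} is a time-dependent variant of the two-particle moment argument of \cite{FJ,Ta}, and Lemma \ref{lem:smooth} follows an idea of Debussche \& Romito \cite{DR}.

Section \ref{S:P} contains the estimates in Wiener spaces. In Section \ref{S:M} we rewrite the problem as a quadratic hierarchy and state the results. Sections \ref{S:T1} and \ref{S:T2} contain the proofs for bounded and for long time intervals.

\section{Preliminaries}\label{S:P}

Let $\TT^d=(\RR/2\pi\ZZ)^d$, with Lebesgue measure normalized to mass one, and let $|x|$ be the distance to the origin. For $f$ on $(\TT^d)^m$ and $\xi=(\xi_1,\dots,\xi_m)\in(\ZZ^d)^m$ we set $\hat f(\xi)=\langle f,e^{-i\xi\cdot x}\rangle$. With $\jb{k}=1+|k|$, the weighted Wiener algebra $A^\sigma$ has the norm
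\[
\|\phi\|_{A^\sigma}=\sum_\xi w(\xi)|\hat\phi(\xi)|,\qquad w(\xi)=\prod_{i=1}^m\jb{\xi_i}^\sigma .
\]
For a fixed $\sigma\in(0,\frac14]$ we use the dual quantities
\[
[f]_0=\sup_\xi\frac{|\hat f(\xi)|}{w(\xi)},\qquad [f]_n=\sup_{\xi\neq0}\frac{|\hat f(\xi)|}{|\xi|^nw(\xi)}\quad(n=1,2).
\]
The last two are only applied when $\hat f(0)=0$. We have $[f]_0\le\|f\|_{\TV}$, $[f]_2\le[f]_1$ and $[f\otimes g]_n\le[f]_n[g]_0$. Evolution equations are understood for each Fourier coefficient.

\begin{lem}[Energy estimate]\label{lem:energy}
Let $\omega$ be an even multiplier with $\omega(\xi)\ge\alpha|\xi|^2$, $\alpha>0$, and let $\lambda>0$. If $\partial_tf+\omega(D)f+\lambda f=h_1+h_2$, then
\[
[f(t)]_0\le[f(0)]_0+(\alpha\lambda)^{-1/2}\sup_{s\le t}[h_1(s)]_1+\alpha^{-1}\sup_{s\le t}[h_2(s)]_2 .
\]
If $h_1=0$, one may take $\lambda=0$.
\end{lem}

\begin{proof}
Let $\phi$ be a trigonometric polynomial and $\phi_s=e^{-s(\omega(D)+\lambda)}\phi$. Then
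\begin{equation}\label{eq:wiener}
\frac{d}{ds}\|\phi_s\|_{A^\sigma}+\|(\omega(D)+\lambda)\phi_s\|_{A^\sigma}=0 .
\end{equation}
Since $\omega+\lambda$ dominates both $\alpha|\xi|^2$ and $\sqrt{\alpha\lambda}\,|\xi|$, we get
\[
\alpha\int_0^\infty\|\Delta\phi_s\|_{A^\sigma}ds\le\|\phi\|_{A^\sigma},\qquad \sqrt{\alpha\lambda}\int_0^\infty\||D|\phi_s\|_{A^\sigma}ds\le\|\phi\|_{A^\sigma}.
\]
Insert these bounds in $\langle f(t),\phi\rangle=\langle f(0),\phi_t\rangle+\int_0^t\langle h_1(s)+h_2(s),\phi_{t-s}\rangle ds$.
\end{proof}

We denote by $\cK_\kappa$ the class of odd fields $K:\TT^d\to\RR^d$, with $K(0)=0$, which are $C^{d+1}$ away from the origin and satisfy
\[
|\nabla^nK(x)|\le\kappa|x|^{-1-n},\qquad 0\le n\le d+1 .
\]
Fix a smooth even function $\chi$ with $1_{B(0,1/2)}\le\chi\le1_{B(0,1)}$. For $0<r\le1$, the far part of $K$ is $K^r=K(1-\chi(\cdot/r))$.

Let $L$ be an odd field with $|L(x)|\le C/|x|$, and let $f$ be a finite measure invariant under the exchange $s_{ij}$ of $x_i$ and $x_j$. We define
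\[
\langle\cL^L_{ij}f,\phi\rangle=\frac12\int L(x_i-x_j)\cdot\big(\Psi(x)-\Psi(s_{ij}x)\big)f(dx),\qquad\Psi=(\nabla_i-\nabla_j)\phi .
\]
The integrand is bounded. If $L(x_i-x_j)f$ is a finite measure, then $\cL^L_{ij}f=-(\nabla_i-\nabla_j)\cdot(L(x_i-x_j)f)$. When $f$ depends on an extra variable $x_*$, we put $\cC^L_if=\int\cL^L_{i*}f\,dx_*$.

\begin{lem}[Interaction estimates]\label{lem:inter}
Let $K\in\cK_\kappa$, $0<r\le1$ and $0<c<1$. For $f$ and $L$ as above,
\begin{align}
[\cL^L_{ij}f]_2&\le C\int|x_i-x_j|\,|L(x_i-x_j)|\,|f|(dx),\label{eq:near}\\
[\cL^{K^r}_{ij}f]_2&\le Cr^{-2\sigma}[f]_0,\label{eq:far}\\
\|\cL^K_{ij}f\|_{H^{c-2}}&\le C\|f\|_{H^c}.\label{eq:hardy}
\end{align}
The constants do not depend on $r$. The same bounds hold for $\cC_i$, with $j=*$.
\end{lem}

\begin{proof}
Take $(i,j)=(1,2)$ and $q=\xi_1-\xi_2$. For $\phi=e^{-i\xi\cdot x}$ we have $|\Psi(x)-\Psi(s_{12}x)|\le|q|^2|x_1-x_2|$. This gives \eqref{eq:near}.

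For \eqref{eq:far}, write $K^r$ as the periodization of a sum of pieces on $\RR^d$, living at dyadic scales $\ell$ with $r\lesssim\ell\lesssim1$. After $d+1$ integrations by parts, the Fourier transform of such a piece is bounded by $C\ell^{d-1}(1+\ell|\eta|)^{-d-1}$. Its gradient is bounded by $\ell$ times the same quantity. Summing over $\ell$, we find that $\hat K^r$ extends to $\RR^d$ with
\begin{equation}\label{eq:symbol}
|\hat K^r(\eta)|+\jb{\eta}|\nabla\hat K^r(\eta)|\le C\jb{\eta}^{1-d}(1+r|\eta|)^{-1}.
\end{equation}
By the symmetry of $f$, the coefficient $\hat f(\xi_1-\eta,\xi_2+\eta,\dots)$ is invariant under $\eta\mapsto q-\eta$. As $\hat K^r$ is odd,
\[
\widehat{\cL^{K^r}_{12}f}(\xi)=-\frac i2\sum_\eta q\cdot\big(\hat K^r(\eta)-\hat K^r(\eta-q)\big)\hat f(\xi_1-\eta,\xi_2+\eta,\dots).
\]
The summand has the same invariance. It is thus enough to treat $|\eta|\le|q-\eta|$ and $q\ne0$. In this range
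\[
\big|q\cdot\big(\hat K^r(\eta)-\hat K^r(\eta-q)\big)\big|\le C|q|^2\jb{\eta}^{-d}(1+r|\eta|)^{-1}.
\]
Indeed, use \eqref{eq:symbol} and the mean value theorem if $|\eta|\ge2|q|$, and use \eqref{eq:symbol} and $\jb{\eta}\le3|q|$ otherwise. The coefficient of $f$ is at most $[f]_0w(\xi)\jb{\eta}^{2\sigma}$. Since $\sum_\eta\jb{\eta}^{2\sigma-d}(1+r|\eta|)^{-1}\le Cr^{-2\sigma}$, we obtain \eqref{eq:far}.

Finally, recall Hardy's inequality $\||x|^{-a}u\|_{L^2(\TT^d)}\le C\|u\|_{H^a}$ for $0<a<d/2$. Applying it in the variable $x_1$ with $a=c$ and $a=1-c$ yields
\[
\int|K(x_1-x_2)||f||\psi|\,dx\le C\|f\|_{H^c}\|\psi\|_{H^{1-c}},
\]
and \eqref{eq:hardy} follows by duality. The bounds for $\cC_i$ are obtained by setting $\xi_*=0$.
\end{proof}

\section{Reformulation of the problem and main results}\label{S:M}

\subsection{Reformulation}
Fix $K\in\cK_\kappa$. To cover systems that collapse, we permit a cutoff below an exponentially small distance, but we do not require one.

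\begin{definition}\label{def:sol}
Let $K_N\in\cK_\kappa$ agree with $K$ on $\{|x|\ge e^{-\sqrt N}\}$. The choice $K_N=K$ is allowed. A particle system on $[0,T]$ is a weak solution of \eqref{eq:sde} with force $K_N$, such that the $X_i(0)$ are independent with density $\rho_0$ and $\int_0^T|K_N(X_i-X_j)|dt<\infty$ almost surely.
\end{definition}

It is convenient to normalize the marginals by
\[
\langle f_m(t),\phi\rangle=N^{-m}\,\EE\sum_{i_1,\dots,i_m\text{ distinct}}\phi(X_{i_1}(t),\dots,X_{i_m}(t)).
\]
Then $\|f_m\|_{\TV}\le1$, and $F_m=c_mf_m$ for $m\le N$, where $c_m=\prod_{k<m}(1-k/N)^{-1}$. We define $g_m$ from $f_m$ as in \eqref{eq:G}. Equivalently, as formal series in $\varphi$,
\begin{equation}\label{eq:gen}
\log\EE\prod_{i=1}^N\Big(1+\frac{\varphi(X_i)}N\Big)=\sum_{m\ge1}\frac1{m!}\langle g_m,\varphi^{\otimes m}\rangle .
\end{equation}
In particular,
\begin{equation}\label{eq:init}
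g_m(0)=(-1)^{m-1}(m-1)!\,N^{1-m}\rho_0^{\otimes m}.
\end{equation}
The next lemma, of a type used by F\'eray \cite{Fe}, shows that it suffices to study $g_m$.

\begin{lem}\label{lem:convert}
For $|S|\le N$ we have $G_S=\sum_{\pi\vdash S}\gamma_\pi\prod_{B\in\pi}g_B$, where $\gamma_\pi$ is a rational function of $N$ and $\gamma_\pi=O(N^{1-|\pi|})$.
\end{lem}

\begin{proof}
For a set $\mathcal S$ of blocks, let $n(\mathcal S)$ be the sum of their sizes. Define $\gamma$ recursively by $c_{n(\mathcal S)}=\sum_{\Pi\vdash\mathcal S}\prod_{\mathcal U\in\Pi}\gamma_{\mathcal U}$. The stated expression for $G_S$ then satisfies \eqref{eq:G}, and so it is the right one.

We have $\log c_n=\sum_{j\ge1}N^{-j}p_j(n)$, where $p_j(n)=j^{-1}\sum_{k<n}k^j$ is a polynomial of degree $j+1$ with $p_j(0)=0$. A finite difference of order $|\mathcal T|$ annihilates polynomials of lower degree. Hence
\[
u_{\mathcal T}:=\exp\Big(\sum_{\mathcal U\subset\mathcal T}(-1)^{|\mathcal T|-|\mathcal U|}\log c_{n(\mathcal U)}\Big)-1=O(N^{1-|\mathcal T|}).
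\]
By M\"obius inversion, $c_{n(\mathcal S)}=\prod_{\emptyset\ne\mathcal T\subset\mathcal S}(1+u_{\mathcal T})$. Expanding this product shows that $\gamma_\pi$ is the sum of $\prod u_{\mathcal T}$ over the families of sets $\mathcal T$ that form a connected hypergraph on $\pi$. Such a family satisfies $\sum(|\mathcal T|-1)\ge|\pi|-1$.
\end{proof}

For a field $L$, set
\[
e^L_S=\partial_tf_S-\Delta f_S-\frac1N\sum_{\{i,j\}\subset S}\cL^L_{ij}f_S-\sum_{i\in S}\cC^L_if_{S\cup\{*\}}.
\]
It\^o's formula gives the BBGKY hierarchy $e_S^{K_N}=0$. Expectations may be taken because the symmetrized drift is bounded. To pass to correlations, define
\[
\Pi^S_{ij}[g]=g_S+\sum_{A\sqcup B=S,\ i\in A,\ j\in B}g_Ag_B,
\]
which is symmetric in $x_i$ and $x_j$, and
\[
\cH^L_S[g]=\partial_tg_S-\Delta g_S-\frac1N\sum_{\{i,j\}\subset S}\cL^L_{ij}\Pi^S_{ij}[g]-\sum_{i\in S}\cC^L_i\Pi^{S\cup\{*\}}_{i*}[g].
\]
Sorting partitions by the blocks that contain $i$ and $j$ gives $f_S=\sum_{\{i,j\}\subset U\subset S}\Pi^U_{ij}[g]f_{S\setminus U}$, with $f_\emptyset=1$. By the Leibniz rule,
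\begin{equation}\label{eq:residual}
e^L_S=\sum_{\emptyset\ne U\subset S}\cH^L_U[g]\,f_{S\setminus U}.
\end{equation}

We now look for a formal solution $\sum_jN^{-j}g^{(j)}_m$ of $\cH^K=0$ with the data \eqref{eq:init}. Put $g^{(0)}_1=\rho$ and $g^{(j)}_m=0$ for $j<m-1$. The equations of order $j<m-1$ then hold, because each of their terms vanishes. The equation with $(m,j)=(1,0)$ is \eqref{eq:pde}. For $j\ge1$ and $m\le j+1$ we obtain
\begin{equation}\label{eq:coeff}
\partial_tg^{(j)}_m=\Delta g^{(j)}_m+\cP^Kg^{(j)}_m+h^{(j)}_m .
\end{equation}
Here
\[
\cP^Lf=-\sum_{i=1}^m\nabla_i\cdot\big((L*\rho)(x_i)f+\rho(x_i)\,L*_if\big)
\]
collects the terms of $\cC_i^L\Pi_{i*}$ in which one factor is $\rho$, and $*_i$ is convolution in $x_i$. The source $h^{(j)}_m$ consists of $\sum_i\cC^K_ig^{(j)}_{m+1}$ and of operators $\cL^K,\cC^K$ applied to symmetric sums of products of coefficients of order less than $j$. So \eqref{eq:coeff} can be solved for increasing $j$ and, at fixed $j$, for $m=j+1,j,\dots,1$.

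\subsection{Main results}

\begin{theorem}[Size of chaos on bounded time intervals]\label{T1}
Let $d\ge2$ and $K\in\cK_\kappa$, with $\kappa$ arbitrary. Let $\rho$ be a smooth probability solution of \eqref{eq:pde} on $[0,T]$. There are functions $G^{(j)}_m\in L^\infty(0,T;L^2)$, independent of $N$ and with $G^{(0)}_1=\rho$, such that the following holds. For all $m\ge1$, $J\ge m-1$, $N\ge m$ and every particle system in the sense of Definition \ref{def:sol},
\begin{equation}\label{eq:main}
\sup_{t\le T}\Big\|G_m(t)-\sum_{j=m-1}^JN^{-j}G^{(j)}_m(t)\Big\|_{\TV}\le CN^{-J-1}.
\end{equation}
In particular,
\[
\sup_{t\le T}\|G_m(t)\|_{\TV}\le CN^{1-m}.
\]
The same statements hold for $g_m$, with the coefficients given by \eqref{eq:coeff}. The constant depends only on $d,\kappa,m,J,T$ and $\sup_{t\le T}\|\rho(t)\|_{A^1}$.
\end{theorem}

\begin{remark}
For the supercritical Keller--Segel model, $T$ may be any time before the blow-up of $\rho$. The constant is independent of the cutoff, and the total variation norm is weakly lower semicontinuous. Hence \eqref{eq:main} also holds for every limit law obtained by removing the cutoff at fixed $N$.
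\end{remark}

\begin{remark}
Let $\mu=N^{-1}\sum_i\delta_{X_i}$ and let $\phi$ be bounded and measurable. Taking $\varphi=N(e^{\theta\phi/N}-1)$ in \eqref{eq:gen}, the $m$-th cumulant of $\langle\mu,\phi\rangle$ is
\[
\sum_{\pi\vdash\{1,\dots,m\}}N^{|\pi|-m}\Big\langle g_{|\pi|},\bigotimes_{B\in\pi}\phi^{|B|}\Big\rangle .
\]
It is therefore bounded by $CN^{1-m}\|\phi\|_\infty^m$ and has a complete expansion. This exponent is already attained by independent particles.
\end{remark}

Our second result concerns solutions that relax to a stable uniform state. Note that $ik\cdot\hat K(k)$ is real, because $K$ is real and odd.

\begin{theorem}[Size of chaos for long times]\label{T2}
Let $K\in\cK_\kappa$ and let $\rho$ be a global smooth probability solution of \eqref{eq:pde}. Assume that
\begin{equation}\label{eq:stable}
\lim_{t\to\infty}\|\rho(t)-1\|_{A^1}=0,\qquad\inf_{k\ne0}\Big(1+\frac{ik\cdot\hat K(k)}{|k|^2}\Big)>0 .
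\end{equation}
Then \eqref{eq:main} holds with $T=\exp(N^{1/6})$ and a constant depending only on $K,\kappa,\rho,m,J$.

For the vortex model $K_N=K=\beta\nabla^\perp V$, with any $\beta$ and any smooth density $\rho_0$, condition \eqref{eq:stable} holds and moreover
\[
\sup_{t\ge0}\|F_1(t)-\rho(t)\|_{\TV}\le\frac CN,\qquad\sup_{t\ge0}\|G_m(t)\|_{\TV}\le C_mN^{1-m}\quad(2\le m\le N).
\]
\end{theorem}

\begin{remark}
For the planar Coulomb gas and for the subcritical Keller--Segel model, the relaxation required in \eqref{eq:stable} is established in \cite{CRS2} and \cite{CRS1}, respectively. We do not track the growth of the constants in $m$. Forces more singular than $1/|x|$, such as the Coulomb force for $d\ge3$, and second order dynamics are not covered.
\end{remark}

\section{Proof of Theorem \ref{T1}: Size of chaos on bounded time intervals}\label{S:T1}

The argument has five steps. We first construct the coefficients (Subsection \ref{ss:lin}). The energy estimate then shows that the empirical measure stays close to $\rho$, which gives the rough bound $g_m=O(N^{-m/3})$ (Subsection \ref{ss:apriori}). Next we prove that very close pairs are rare, so that $K_N$ may be replaced by $K^r$ (Subsection \ref{ss:pairs}). The rough bound closes the hierarchy at a high level $M$. A second use of the energy estimate makes the remainder of the expansion smaller than any power of $1/N$ in the norm $[\,\cdot\,]_0$ (Subsection \ref{ss:rem}). This is enough to pass to total variation (Subsection \ref{ss:tv}).

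Throughout, $M\ge1$ is a fixed integer and
\[
r=N^{-4M},\qquad\sigma=\frac1{400M},\qquad\text{so that}\quad r^{1/4}=N^{-M},\quad r^{-2\sigma}=N^{1/50}.
\]
Constants may depend on $M$. We may assume that $N$ is large, since $\|G_m\|_{\TV}$ and $\|g_m\|_{\TV}$ are bounded in terms of $m$ alone. In particular, $K_N-K^r$ is supported in $\{|x|\le r\}$.

\subsection{The linearized equation}\label{ss:lin}

\begin{lem}\label{lem:lin}
Let $L\in\{K,K^r\}$, and consider $\partial_tf=\Delta f+\cP^Lf+h$ on $(\TT^d)^m$, with $\hat h(0)=0$.
\begin{itemize}
\item[(a)] If $[f]_0$ is bounded on $[0,t]\subset[0,T]$, then $\sup_{[0,t]}[f]_0\le C\big([f(0)]_0+\sup_{[0,t]}[h]_2\big)$.
\item[(b)] Let $0<c'<c<1$. For $f(0)\in H^c$ and $h\in L^\infty(0,T;H^{c-2})$ there is a unique solution bounded in $H^{c'}$, and $\sup\|f\|_{H^{c'}}\le C\big(\|f(0)\|_{H^c}+\sup\|h\|_{H^{c-2}}\big)$.
\end{itemize}
\end{lem}

\begin{proof}
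We have
\begin{equation}\label{eq:P}
\widehat{\cP^Lf}(\xi)=-i\sum_{l=1}^m\sum_\eta\hat\rho(\eta)\,\xi_l\cdot\big(\hat L(\eta)+\hat L(\xi_l-\eta)\big)\hat f(\dots,\xi_l-\eta,\dots).
\end{equation}
The coefficients $\hat L$ are bounded, and shifting $\xi_l$ by $\eta$ changes $w(\xi)$ and $\jb{\xi}^{c'}$ by at most a factor $\jb{\eta}$. Thus
\begin{equation}\label{eq:Pbound}
[\cP^Lf]_1\le C\|\rho\|_{A^1}[f]_0,\qquad\|\cP^Lf\|_{H^{c'-1}}\le C\|\rho\|_{A^1}\|f\|_{H^{c'}}.
\end{equation}
For (a), apply Lemma \ref{lem:energy} to $e^{-\lambda t}f$ with $h_1=e^{-\lambda t}\cP^Lf$, and take $\lambda$ large enough to absorb this term.

For (b), note that on mean-free functions $e^{s\Delta}$ maps $H^{c-2}$ to $H^{c'}$ with norm at most $Cs^{-1+(c-c')/2}e^{-s/2}$. It maps $H^{c'-1}$ to $H^{c'}$ with norm at most $Cs^{-1/2}e^{-s/2}$. So Duhamel's formula is a contraction for the norm $\sup_te^{-\lambda t}\|f\|_{H^{c'}}$ when $\lambda$ is large.
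\end{proof}

Tensor products of $H^c$ functions belong to $H^c$. By \eqref{eq:hardy}, Lemma \ref{lem:lin}(b) and induction, the equations \eqref{eq:coeff} have symmetric solutions with
\begin{equation}\label{eq:coeffbound}
\sup_{t\le T}\|g^{(j)}_m(t)\|_{H^c}\le C_{m,j,c}\qquad\text{for all }c<1 .
\end{equation}
Set $\bar g_m=\sum_{j\le M}N^{-j}g^{(j)}_m$. By construction, $\cH^K_S[\bar g]$ is a finite sum of operators $\cL^K,\cC^K$ applied to symmetric $L^2$ functions of size $O(N^{-M-1})$. We apply \eqref{eq:near} to these terms with $L=K$. We also apply it with $L=K-K^r$, using that $\int_{|x_i-x_j|\le r}|f|\le Cr^{d/2}\|f\|_{L^2}$. The result is
\begin{equation}\label{eq:resbar}
\sup_{t\le T}\big[\cH^{K^r}_S[\bar g]\big]_2\le CN^{-M},\qquad|S|\le M .
\end{equation}

\subsection{\emph{A priori} estimates for the empirical measure}\label{ss:apriori}
Let $\mu=N^{-1}\sum_i\delta_{X_i}$ and $\nu=\mu-\rho$. The function $t\mapsto[\nu(t)]_0$ is continuous, because $|\hat\nu|\le2$ and $w(k)\to\infty$. Define the stopping time
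\[
\tau=\inf\{t\le T:\ [\nu(t)]_0\ge N^{-1/3}\},\qquad\inf\emptyset=\infty .
\]
For $0<\delta\le1$, the function $\chi(\cdot/2\delta)$ dominates $1_{\{|x|\le\delta\}}$. Its Fourier coefficients are bounded by $C\delta^d(1+\delta|\eta|)^{-d-1}$. Writing $\mu=\rho+\nu$, we deduce that
\begin{align}
\sup_x\mu(\{y:|x-y|\le\delta\})&\le C\delta^d+C\delta^{-\sigma}[\nu]_0,\label{eq:ball}\\
(\mu\otimes\mu)(\{|x-y|\le\delta\})&\le C\delta^d+C\delta^{-2\sigma}[\nu]_0^2.\label{eq:diag}
\end{align}

\begin{lem}\label{lem:conc}
We have $\varepsilon_N:=\PP(\tau\le T)\le C(1+T)\exp(-cN^{1/5})$ for some $c>0$.
\end{lem}

\begin{proof}
By It\^o's formula,
\[
d\nu=(\Delta\nu+\cP^{K^r}\nu+h)\,dt+d\mathcal M,
\]
where
\[
h=\cC^{K^r}(\nu\otimes\nu)+\cC^{K_N-K^r}(\mu\otimes\mu)-\cC^{K-K^r}(\rho\otimes\rho).
\]
The real and imaginary parts of $\hat{\mathcal M}(k)$ are continuous martingales, whose quadratic variations grow at rate at most $2|k|^2/N$. By \eqref{eq:far}, \eqref{eq:near} and \eqref{eq:diag},
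\[
[h]_2\le Cr^d+CN^{1/50}[\nu]_0^2 .
\]

Let $Z$ solve $dZ=\Delta Z\,dt+d\mathcal M$ with $Z(0)=\nu(0)$. Then $\hat Z(0)=0$ at all times. For $k\ne0$ and $l\le|k|^2t\le l+1$ we have
\[
|\hat Z(t,k)|\le|\hat\nu(0,k)|+\Big|\int_0^te^{|k|^2s-l}\,d\hat{\mathcal M}(s,k)\Big| .
\]
The last integral is a martingale with quadratic variation at most $C/N$ on this time range. We use Hoeffding's inequality for $\hat\nu(0,k)$ and the exponential martingale inequality for the integral. Summing over $k$ and $l$,
\[
\PP\Big(\sup_{t\le T}[Z]_0>N^{-2/5}\Big)\le C\sum_{k\ne0}(1+T|k|^2)e^{-cN^{1/5}\jb{k}^{2\sigma}}\le C(1+T)e^{-cN^{1/5}}.
\]

Consider the complementary event. The difference $\nu-Z$ solves the equation of Lemma \ref{lem:lin} with zero initial value and source $h+\cP^{K^r}Z$. If $\tau\le T$, then Lemma \ref{lem:lin}(a) and \eqref{eq:Pbound} give
\[
N^{-1/3}=[\nu(\tau)]_0\le C\big(N^{-2/5}+r^d+N^{1/50}N^{-2/3}\big).
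\]
This is false for large $N$.
\end{proof}

We write $g'_1=g_1-\rho$ and $g'_m=g_m$ for $m\ge2$. The family $\bar g'$ is defined in the same way.

\begin{lem}\label{lem:rough}
For $m\le M+1$ we have $\sup_{t\le T}\big([g'_m]_0+[\bar g'_m]_0\big)\le CN^{-m/3}$.
\end{lem}

\begin{proof}
The bound on $\bar g'$ follows from \eqref{eq:coeffbound}, because $\bar g_1'=O(N^{-1})$ and $\bar g_m=O(N^{1-m})$.

Let $\theta_1,\dots,\theta_m$ be commuting variables with $\theta_l^2=0$, and put $\theta_S=\prod_{l\in S}\theta_l$. Take $\varphi=\sum_l\theta_le^{-i\xi_l\cdot x}$. Expanding the logarithm,
\[
\prod_{i=1}^N\Big(1+\frac{\varphi(X_i)}N\Big)=\exp\Big(\langle\rho,\varphi\rangle+\sum_{S\ne\emptyset}\theta_SY_S\Big),
\]
where $Y_{\{l\}}=\hat\nu(\xi_l)$ and $|Y_S|\le(|S|-1)!\,N^{1-|S|}$ for $|S|\ge2$. All the $Y_S$ are bounded. On $\{\tau>T\}$ they satisfy $|Y_S|\le CN^{-|S|/3}w(\xi_S)$.

This type of bound is multiplicative over disjoint sets. By Lemma \ref{lem:conc}, it therefore holds for the coefficient of $\theta_S$ in $\EE\exp(\sum\theta_UY_U)$, and then also in the logarithm of this expectation. By \eqref{eq:gen}, the latter coefficient is $\hat g'_S(\xi_S)$.
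\end{proof}

\subsection{Close pairs}\label{ss:pairs}
We abbreviate $X_{ij}=X_i-X_j$ and $x_{ij}=x_i-x_j$.

\begin{lem}\label{lem:pairs}
For all $t\le T$ and $0<\delta\le1$,
\[
\EE\Big[1_{\{\tau>t\}}\,N^{-2}\sum_{i\ne j}1_{\{|X_{ij}(t)|\le\delta\}}\Big]\le C\delta^{1/4}.
\]
\end{lem}

\begin{proof}
Let $D(z)=2\sum_{l=1}^d(1-\cos z_l)$. It is comparable to $|z|^2$ and satisfies $|\nabla D|^2\le4D$ and $\Delta D=2d-D$. For $s\le t$ put
\[
\vartheta=t-s+\delta^2,\qquad Y=\vartheta+\frac D{32},\qquad\phi=\frac{\vartheta^{7/8}}Y,\qquad W=\frac\phi Y .
\]
With $y=\vartheta/Y\in(0,1]$, a computation gives
\begin{equation}\label{eq:super}
(\partial_s+2\Delta)\phi\le W\Big(-\frac7{8y}+1-\frac d8+\frac{1-y}2\Big)+2\phi\le-\frac W8+2\phi .
\end{equation}
In the last step we used $1/y\ge2-y$ and $d\ge2$. Furthermore,
\[
|\nabla\phi|\le C|z|W,\qquad|\nabla^2\phi|\le CW,\qquad|z|^2W\le C\phi,
\]
and $W(z')\le CW(z)$ whenever $|z'|\ge|z|/4$.

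Consider $\Phi_s=N^{-2}\sum_{i\ne j}\phi(s,X_{ij}(s))$. The force contributes to its drift the amount
\[
\frac1{3N^3}\sum_{i,j,k}\Sigma(X_i,X_j,X_k),\qquad\Sigma(x_1,x_2,x_3)=\sum_{(a,b,c)}K_N(x_{ac})\cdot\nabla\phi(x_{ab}),
\]
where $(a,b,c)$ runs over the permutations of $(1,2,3)$. If the three points coincide, then $\Sigma=0$. Otherwise, label them so that $\ell=|x_{12}|$ is the smallest distance, and let $\Lambda>0$ be the largest. Then $|x_{13}|,|x_{23}|\in[\Lambda/2,\Lambda]$, and
\begin{align*}
\Sigma={}&\nabla\phi(x_{12})\cdot\big(K_N(x_{13})-K_N(x_{23})\big)+K_N(x_{12})\cdot\big(\nabla\phi(x_{13})-\nabla\phi(x_{23})\big)\\
&+K_N(x_{13})\cdot\nabla\phi(x_{23})+K_N(x_{23})\cdot\nabla\phi(x_{13}).
\end{align*}
The two differences are bounded by $C\ell\Lambda^{-2}$ and $C\ell W(x_{13})$, respectively. This follows from the mean value theorem if $\ell\le\Lambda/4$, and from the size of each term if $\ell>\Lambda/4$. Hence
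\[
|\Sigma|\le C\ell^2\Lambda^{-2}W(x_{12})+CW(x_{13}).
\]
Distinguishing the cases $\Lambda\le\delta_0$ and $\Lambda>\delta_0$, we get for any $\delta_0\in(0,1]$
\[
|\Sigma|\le C\sum_{(a,b,c)}1_{\{x_{ab}\ne0\}}\Big(W(x_{ab})1_{\{|x_{ac}|\le\delta_0\}}+\delta_0^{-2}\phi(x_{ab})\Big).
\]
By \eqref{eq:ball}, for $s<\tau$ the contribution of the force is therefore at most
\[
C\big(\delta_0^d+\delta_0^{-\sigma}N^{-1/3}\big)N^{-2}\sum_{i\ne j}W(X_{ij})+C\delta_0^{-2}\Phi_s .
\]
Fix $\delta_0$ small and then take $N$ large, independently of $\delta$ and $t$. The first term is then absorbed by \eqref{eq:super}, so the drift of $\Phi_s$ is at most $C\Phi_s$ before $\tau$.

With $t_0=\max(t-1,0)$ it follows that $\EE[1_{\{\tau>t\}}\Phi_t]\le C\,\EE\Phi_{t_0}$. If $t\ge1$, then $\Phi_{t_0}\le1$. If $t<1$, then $\EE\Phi_0\le C$, because $\phi\le C|z|^{-1/4}$ and $\rho_0$ is bounded. Finally, $\phi(t,z)\ge c\delta^{-1/4}$ for $|z|\le\delta$.
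\end{proof}

Taking $\delta=r$ gives $f_2(\{|x_{12}|\le r\})\le CN^{-M}+\varepsilon_N\le CN^{-M}$. The two-particle marginals of $f_m$ are dominated by $f_2$. Since $e^{K_N}_S=0$, estimate \eqref{eq:near} with $L=K_N-K^r$ yields $[e^{K^r}_S]_2\le CN^{-M}$. By \eqref{eq:residual} and induction on $|S|$,
\begin{equation}\label{eq:restrue}
\sup_{t\le T}\big[\cH^{K^r}_S[g]\big]_2\le CN^{-M},\qquad|S|\le M .
\end{equation}

\subsection{The remainder in the dual of the Wiener algebra}\label{ss:rem}
Let $R_m=g_m-\bar g_m$ and $a_m=\sup_{t\le T}[R_m]_0<\infty$. By \eqref{eq:init}, $R_m(0)=0$ for $m\le M$. For $|S|=m\le M$, we subtract the two hierarchies to obtain
\begin{align*}
(\partial_t-\Delta-\cP^{K^r})R_S={}&\sum_{i\in S}\cC^{K^r}_i\Big(R_{S\cup\{*\}}+\sum_{\substack{A\sqcup B=S\cup\{*\}\\ i\in A,\ *\in B}}\big(g'_Ag'_B-\bar g'_A\bar g'_B\big)\Big)\\
&+\frac1N\sum_{\{i,j\}\subset S}\cL^{K^r}_{ij}\big(\Pi^S_{ij}[g]-\Pi^S_{ij}[\bar g]\big)+\cH^{K^r}_S[g]-\cH^{K^r}_S[\bar g].
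\end{align*}
The arguments of $\cC_i$ and $\cL_{ij}$ have the symmetry required in Lemma \ref{lem:inter}. Each difference of products is a sum of two terms with one factor $R_p$, $p\le m$.

In the first line, the other factor is $O(N^{-(m+1-p)/3})$ by Lemma \ref{lem:rough}. In the second line it is $O(N^{-(m-1-p)/3})$, and there is an extra factor $1/N$. The term $R_S/N$ is at most $N^{-1/3}a_m$. Thus Lemma \ref{lem:lin}(a), together with \eqref{eq:far}, \eqref{eq:resbar} and \eqref{eq:restrue}, gives
\[
a_m\le CN^{1/50}\Big(a_{m+1}+\sum_{p=1}^mN^{-(m+1-p)/3}a_p\Big)+CN^{-M},\qquad1\le m\le M .
\]
At the top level, Lemma \ref{lem:rough} provides $a_{M+1}\le CN^{-(M+1)/3}$. We combine all the levels in the single functional
\[
\mathcal E=\max_{m\le M}N^{m/6}a_m .
\]
It satisfies
\[
\mathcal E\le CN^{1/50-1/6}\big(\mathcal E+N^{-(M+1)/6}\big)+CN^{-5M/6}.
\]
For large $N$ the term with $\mathcal E$ on the right is absorbed. We conclude that
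\begin{equation}\label{eq:weak}
\sup_{t\le T}[R_m(t)]_0\le CN^{-M/6},\qquad m\le M .
\end{equation}

\subsection{Total variation estimates}\label{ss:tv}
Because $M$ is arbitrary, a small amount of regularity is enough to upgrade \eqref{eq:weak}.

\begin{lem}\label{lem:smooth}
For $m\le M$, $t\le T$ and $0<s\le1$ we have $\|(1-e^{s\Delta})g_m(t)\|_{\TV}\le C(s^{1/32}+\varepsilon_N)$.
\end{lem}

\begin{proof}
The measure $g_m$ is a combination of tensor products of the $f_p$, $p\le m$, and the heat semigroup tensorizes. It is thus enough to treat $f_m$.

Let $\phi$ be smooth and symmetric, with $|\phi|\le1$, and set $\psi_u=e^{(t-u)\Delta}(1-e^{s\Delta})\phi$. The operator $(1-e^{s\Delta})e^{v\Delta}$ has norm at most $C\min(1,s/v)$ on $L^\infty$. By the smoothing of the heat semigroup,
\[
\|\nabla\psi_u\|_{C^{7/8}}\le C(t-u)^{-15/16}e^{-(t-u)/4}\min\Big(1,\frac s{t-u}\Big)\le Cs^{1/32}(t-u)^{-31/32}e^{-(t-u)/4}.
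\]
Define $U_u=N^{-m}\sum\psi_u(X_{i_1},\dots,X_{i_m})$, where the sum is over distinct indices. Then $|U_u|\le2$. As $\psi$ solves the backward heat equation, the drift of $U$ is
\[
\frac1N\sum_{i<k}K_N(X_{ik})\cdot(\nabla_i-\nabla_k)U_u .
\]
Since $U_u$ is a symmetric function of the particles, $\nabla_kU_u$ is obtained from $\nabla_iU_u$ by exchanging $X_i$ and $X_k$. Therefore
\[
|(\nabla_i-\nabla_k)U_u|\le CN^{-1}\|\nabla\psi_u\|_{C^{7/8}}|X_{ik}|^{7/8}.
\]
Summing Lemma \ref{lem:pairs} over dyadic $\delta$ shows that $\EE[1_{\{\tau>u\}}N^{-2}\sum_{i\ne k}|X_{ik}|^{-1/8}]\le C$. It\^o's formula up to $t\wedge\tau$ now gives
\[
|\EE U_{t\wedge\tau}-\EE U_0|\le Cs^{1/32}.
\]
Moreover, $|\EE U_t-\EE U_{t\wedge\tau}|\le4\varepsilon_N$ and $|\EE U_0|\le\|(1-e^{s\Delta})\rho_0^{\otimes m}\|_{L^1}\le Cs^{1/2}$. Since $\EE U_t=\langle(1-e^{s\Delta})f_m(t),\phi\rangle$, the lemma follows.
\end{proof}

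By \eqref{eq:coeffbound} we have $\|(1-e^{s\Delta})\bar g_m\|_{L^1}\le Cs^{1/4}$. Also,
\[
\|e^{s\Delta}R_m\|_{L^1}\le[R_m]_0\sum_\xi w(\xi)e^{-s|\xi|^2}\le Cs^{-dm}[R_m]_0 .
\]
Together with \eqref{eq:weak} and Lemma \ref{lem:smooth}, this gives
\[
\sup_{t\le T}\|R_m(t)\|_{\TV}\le C\big(s^{-dm}N^{-M/6}+s^{1/32}+\varepsilon_N\big).
\]
Given $m$ and $J$, choose $s=N^{-32(J+1)}$ and $M=6(J+1)(32dm+1)$. The right-hand side is then $O(N^{-J-1})$. So are the terms of $\bar g_m$ of order $j>J$, by \eqref{eq:coeffbound}. This proves \eqref{eq:main} for $g_m$.

Finally, insert these expansions in Lemma \ref{lem:convert} and expand $\gamma_\pi$ in powers of $1/N$. The term of a partition $\pi$ starts at the order
\[
N^{1-|\pi|}\prod_{B\in\pi}N^{1-|B|}=N^{1-m}.
\]
This defines the coefficients $G^{(j)}_m$ and proves Theorem \ref{T1}. \qed

\section{Proof of Theorem \ref{T2}: Size of chaos for long times}\label{S:T2}

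The length of the time interval entered Section \ref{S:T1} in only two places: in the constants of Lemma \ref{lem:lin}, and in the factor $1+T$ of Lemma \ref{lem:conc}. Indeed, Lemma \ref{lem:pairs} uses a time window of length at most one, and the time integral in Lemma \ref{lem:smooth} has an exponentially decaying kernel.

\subsection{Uniform linear estimates}
Assume \eqref{eq:stable}, and let $2\alpha$ be the infimum that appears there. We have $|\hat K-\hat K^r|\le\|K-K^r\|_{L^1}\le Cr^{d-1}$. Hence, for $L\in\{K,K^r\}$ and large $N$,
\[
\omega(\xi):=\sum_{l=1}^m\big(|\xi_l|^2+i\xi_l\cdot\hat L(\xi_l)\big)\ge\alpha|\xi|^2 .
\]
Separating the term $\eta=0$ in \eqref{eq:P}, we write $\Delta+\cP^L=-\omega(D)+\tilde\cP$. The operator $\tilde\cP$ satisfies \eqref{eq:Pbound} with $\|\rho-1\|_{A^1}$ in place of $\|\rho\|_{A^1}$.

Choose $t_1$ so large that this quantity is small for $t\ge t_1$. On $[0,t_1]$ we use Lemma \ref{lem:lin} as it stands. For $t\ge t_1$, Lemma \ref{lem:energy} with $\lambda=0$ gives
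\[
\sup_{[t_1,t]}[f]_0\le[f(t_1)]_0+\alpha^{-1}\sup_{[t_1,t]}[h]_2+C\sup_{[t_1,\infty)}\|\rho-1\|_{A^1}\sup_{[t_1,t]}[f]_0,
\]
and the last term is absorbed. So part (a) of Lemma \ref{lem:lin} holds with a constant independent of $T$.

The same is true of part (b). The semigroup $e^{-s\omega(D)}$ obeys the smoothing bounds used there, with $e^{-\alpha s/2}$ in place of $e^{-s/2}$. These bounds are integrable over $(0,\infty)$, so $\tilde\cP$ is again absorbed for $t\ge t_1$.

For $T=\exp(N^{1/6})$, Lemma \ref{lem:conc} still makes $\varepsilon_N$ smaller than any power of $1/N$. The proof of Theorem \ref{T1} therefore yields the first assertion of Theorem \ref{T2}.

\subsection{Exponential trend to equilibrium for vortices}
Let $K_N=K=\beta\nabla^\perp V$. Then $k\cdot\hat K(k)=0$, and \eqref{eq:pde} is the vorticity form of the Navier--Stokes equations on $\TT^2$. Its smooth solutions are global and converge exponentially to their mean in every Sobolev space. Thus \eqref{eq:stable} holds, and only the times $t\ge\exp(N^{1/6})$ remain to be treated.

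We first recall why vortices do not collide. Before the first collision, consider $H=\sum_{i\ne j}V(X_{ij})$. The drift of the particles is orthogonal to $\nabla H$, and $\Delta V$ is constant away from the origin. So $H$ is a continuous local martingale plus a linear function of time. As $H$ is bounded from below, it cannot tend to $+\infty$ in finite time, which excludes collisions.

Now let $V_\epsilon$ be smooth, even and equal to $V$ outside $B(0,\epsilon)$. The system with force $\beta\nabla^\perp V_\epsilon$, driven by the same Brownian motions, agrees with $X$ on $[0,t]$ with probability tending to one as $\epsilon\to0$. Its drift is divergence free. By the Poincar\'e inequality, its density $F^\epsilon_N$ satisfies
\[
\|F^\epsilon_N(t)-1\|_{L^2}\le e^{-t}\|\rho_0\|_{L^2}^N .
\]
Letting $\epsilon\to0$ and taking marginals, we find for large $N$ and $t\ge\exp(N^{1/6})$ that
\[
\|F_p(t)-1\|_{\TV}\le e^{-t}\|\rho_0\|_{L^2}^N\le e^{-t/2},\qquad p\le N .
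\]
The correlation functions of order $m\ge2$ of the uniform law vanish. Hence $\|G_m(t)\|_{\TV}\le C_me^{-t/2}$ for these times. Since $\|\rho(t)-1\|_{L^2}\le Ce^{-t}$, we also have $\|F_1(t)-\rho(t)\|_{\TV}\le Ce^{-t/2}$. Both bounds are smaller than any power of $1/N$, which completes the proof. \qed

\end{document}
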